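\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newcommand{\B}{{\cal B}}
\newcommand{\K}{{\cal K}}
\newcommand{\T}{{\cal T}}
\newcommand{\M}{{\cal M}}
\newcommand{\Sch}{{\cal S}}
\newcommand{\Part}{{\cal P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lsum}[1]{\text{$\ell^{#1}$-}\bigoplus}

\title{Must $E$ be a Hilbert space\\ if $\B(E)$ is a Grothendieck space?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
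By a theorem of Pfitzner, $\B(\ell^2)$ is a Grothendieck space. We construct a Banach space $E$ with an unconditional basis, not isomorphic to a Hilbert space, such that $\B(E)$ has Pe\l czy\'nski's property (V) and is therefore a Grothendieck space. It is an $\ell^2$-sum of finite-dimensional spaces and a weak Hilbert space, and $E\hat\otimes E^\ast$ has finite cotype. We also construct a weak Hilbert space $E'$ for which $\B(E')$ contains a complemented copy of $\ell^1$. For $\B(E)$ to be a Grothendieck space it is thus neither necessary that $E$ be Hilbertian nor sufficient that it be a weak Hilbert space.
\end{abstract}

\section*{Introduction}

A Banach space is a \emph{Grothendieck space} if the weak$^\ast$ convergent sequences in its dual converge weakly. The name goes back to A.\ Grothendieck's discovery that $\ell^\infty$ has this property. J.\ Bourgain proved it for $H^\infty$ (\cite{Bou}), and H.\ Pfitzner for all von Neumann algebras (\cite{Pfi}). We refer to \cite{GK} for a survey.

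Pfitzner's theorem applies to $\B(\ell^2)$, and one would like to know for which other infinite-dimensional spaces $E$ the space $\B(E)$ of bounded operators is a Grothendieck space. The results so far point in one direction. T.\ Kania showed that the reflexivity of $E$ is not enough (\cite{Kan}), and K.\ Beanland, Kania, and N.\ J.\ Laustsen ruled out the spaces of Tsirelson and Baernstein (\cite{BKL}). These spaces are locally very far from $\ell^2$. This leaves the following questions (see \cite{BKL} and \cite{GK} for this circle of problems):
\begin{itemize}
\item Is $\B(E)$ a Grothendieck space for some $E$ that is not isomorphic to a Hilbert space?
\item Is $\B(E)$ a Grothendieck space for every weak Hilbert space $E$?
\end{itemize}

In this paper, we answer the first question affirmatively (Theorem \ref{main}) and the second one negatively (Theorem \ref{negative}). Both examples are $\ell^2$-sums of finite-dimensional spaces. We know of no earlier example for either question.

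The proof of the positive result compares $\B(E)$ with an algebra $\T$ of triangular matrices. We therefore begin by adapting Bourgain's method to show that $\T$ has property (V).

Next, we use the Schreier families to define finite-dimensional spaces $X(\Omega)$. They can be arbitrarily far from Hilbert space although their subspaces of moderate dimension are uniformly Hilbertian.

The main step comes after that: subspaces of $\B(X(\Omega))$ of moderate dimension factor through $\T$, with a constant that does not depend on the distance from $X(\Omega)$ to Hilbert space. The reason is that, as seen by finitely many functionals, an operator on $X(\Omega)$ is a direct sum of operators on Hilbert couples.

Finally, we assemble the spaces $X(\Omega)$ into the first example, and we obtain the second one from a vector valued variant of them.

All spaces are complex. The letter $C$ denotes absolute constants whose value may change from one occurrence to the next.

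\section{Triangular matrices and property (V)}

A Banach space $Z$ has \emph{property} (V) if every unconditionally converging operator on $Z$ is weakly compact. Equivalently, each bounded subset of $Z^\ast$ that is not relatively weakly compact contains a sequence $(\phi_j)$ such that $\inf_j|\phi_j(x_j)|>0$ for some weakly unconditionally Cauchy series $\sum_jx_j$ (\cite{Pel}). The property passes to quotients, and a dual space with property (V) is a Grothendieck space (see \cite{GK}).

Let $\T_d\subset M_d$ be the algebra of upper triangular $d\times d$ matrices, and set
\[
 \T:=\lsum{\infty}_{d=1}^\infty\T_d\subset\M:=\lsum{\infty}_{d=1}^\infty M_d.
\]
We write $\|\cdot\|_p$ for the norm of the Schatten class $S_p$. Recall that triangular and block triangular truncations are bounded on $S_p$ for $1<p<\infty$, uniformly in the dimension (\cite{GoK}).

The following lemma supplies the analogues of the analytic cut-off functions in \cite{Bou}. Factoring out a triangular matrix before truncating is a device of G.\ Pisier (\cite{Pis2}).

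\begin{lemma}\label{cutoff}
Given $R,\epsilon>0$, there is $N\in\mathbb N$ with the following property. For every $d$ and all positive $b_1,\ldots,b_N\in M_d$ with $\sum_kb_k\le R$, there are $g_1,\ldots,g_N\in\T_d$ such that
\[
 g_k^\ast(1+b_k)g_k\le1\quad(k=1,\ldots,N)
 \qquad\text{and}\qquad\frac1N\sum_k\re g_k\ge1-\epsilon.
\]
\end{lemma}

\begin{proof}
Let $\Delta\colon M_d\to\T_d$ be the truncation. For contractions $v_1,\ldots,v_N\in M_d$, consider the map $c\mapsto(b_k^{1/2}\Delta(cv_k^\ast))_k$. From $S_4$ to $\ell^4_N(S_4)$, its norm is at most $CR^{1/2}N^{1/4}$. The row $(\Delta(cv_k^\ast))_k$ is, after a permutation of its columns, a block triangular truncation of $c\,(v_1^\ast,\ldots,v_N^\ast)$, so its $S_{4/3}$-norm is at most $CN^{1/2}\|c\|_{4/3}$. Multiplying on the left by the column $(b_k^{1/2})_k$ and keeping the diagonal blocks, we see that our map has norm at most $CR^{1/2}N^{1/2}$ from $S_{4/3}$ to $\ell^{4/3}_N(S_{4/3})$. Complex interpolation yields
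\begin{equation}\label{gain}
 \frac1N\sum_k\|b_k^{1/2}\Delta(cv_k^\ast)\|_2^2\le CRN^{-1/4}\|c\|_2^2.
\end{equation}

Let $\psi(x)=\tr(c^\ast xc)$ be a faithful state, put $w_k:=(1+b_k)^{1/2}$, and let
\[
 s_k:=\max\{\re\psi(g):g\in\T_d,\ \|w_kg\|\le1\}\le1.
\]
By the minimax theorem and the density of the faithful states, it suffices to prove that $\frac1N\sum_ks_k\ge1-\epsilon$.

The Hahn--Banach theorem provides $\gamma_k,\delta_k\in M_d$ with $\|\gamma_k\|_2^2=\|\delta_k\|_2^2=s_k$ and
\begin{equation}\label{HB}
 \psi(g)=\tr(\delta_k^\ast w_kg\gamma_k)\qquad(g\in\T_d).
\end{equation}
Let $\eta:=\epsilon/2$, and choose invertible $\beta_k\in\T_d$ with $\beta_k\beta_k^\ast=\gamma_k\gamma_k^\ast+\eta cc^\ast$. Then $\beta_k^{-1}\gamma_k$ and $v_k:=\eta^{1/2}\beta_k^{-1}c$ are contractions. With $y_k:=\eta^{-1/2}\Delta(cv_k^\ast)$, we have
\[
 \psi(y\beta_k^{-1})=\tr(y_k^\ast y)\qquad(y\in\T_d).
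\]
Put $Y_k:=\|y_k\|_2^2$ and $e_k:=\|b_k^{1/2}y_k\|_2^2$. Taking $y=\beta_k$ gives $1\le(1+\eta)Y_k$. Taking $y=y_k$ and using (\ref{HB}) gives $Y_k^2\le s_k\|w_ky_k\|_2^2=s_k(Y_k+e_k)$. Hence
\[
 s_k\ge Y_k-e_k\ge1-\eta-e_k.
\]
By (\ref{gain}), the mean of the $e_k$ is at most $CR\eta^{-1}N^{-1/4}$, which is below $\eta$ for large $N$.
\end{proof}

We also need the subsequence splitting theorem (\cite{Ran}, \cite{RX}). It says that a bounded sequence in the predual of a von Neumann algebra has a subsequence $(\alpha_k+\beta_k)$ such that $(\alpha_k)$ is relatively weakly compact and the $\beta_k$ have mutually orthogonal left supports and mutually orthogonal right supports.

\begin{theorem}\label{TV}
The space $\T$ has property {\rm(V)}.
\end{theorem}

\begin{proof}
Let $(\phi_k)$ be a bounded sequence in $\T^\ast$ without a weakly convergent subsequence. Extend the $\phi_k$ to $\M$ and split them. After passing to a subsequence and rescaling, we have $\phi_k=(\alpha_k+\beta_k)|_\T$ with $(\alpha_k)$ relatively weakly compact and
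\[
 \beta_k(x)=\langle x\xi_k,\eta_k\rangle\qquad(x\in\M)
\]
in the universal representation of $\M$. Here $\|\xi_k\|,\|\eta_k\|\le1$, the $\xi_k$ lie in the ranges of mutually orthogonal projections of $\M^{\ast\ast}$, and so do the $\eta_k$. No subsequence of $(\beta_k|_\T)$ tends to zero in norm. We may thus suppose that $|\beta_k(y_k)|\ge\theta>0$ for contractions $y_k\in\T$.

Put $[x]_k:=\|x\xi_k\|+\|x^\ast\eta_k\|$, and note that
\begin{equation}\label{cs}
 |\beta_k(xy)|+|\beta_k(zx)|\le[x]_k\qquad(\|y\|,\|z\|\le1).
\end{equation}
We claim that, for each infinite $\mathbb I\subset\mathbb N$ and each $\delta>0$, there are $k\in\mathbb I$ and a contraction $g\in\T$ with $[g]_k\le4\delta$ and with $[1-g]_l\le12\delta$ for infinitely many $l\in\mathbb I$.

Take $N$ from Lemma \ref{cutoff} for $R=\delta^{-2}$ and $\epsilon=\delta^2$, and let $k$ range over $N$ elements of $\mathbb I$. Kaplansky's density theorem, applied to columns of orthogonal projections, gives positive $a_k',a_k''\in\M$ with $\sum_ka_k'\le1$, $\sum_ka_k''\le1$, and
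\[
 \|\eta_k-(a_k')^{1/2}\eta_k\|\le\delta,\qquad\|\xi_k-(a_k'')^{1/2}\xi_k\|\le\delta.
\]
In each coordinate, apply the lemma and its mirror image under transposition along the antidiagonal. We get contractions $g_k',g_k''\in\T$ with $\|(a_k')^{1/2}g_k'\|\le\delta$ and $\|g_k''(a_k'')^{1/2}\|\le\delta$ such that the means of $\re g_k'$ and of $\re g_k''$ are at least $1-\delta^2$. In particular, $[g_k'g_k'']_k\le4\delta$.

For each $l$, averaging produces $k$ such that $\re\langle(1-h)\zeta,\zeta\rangle\le4\delta^2$ for $h\in\{g_k',g_k''\}$ and $\zeta\in\{\xi_l,\eta_l\}$. Since $h$ is a contraction, both $\|(1-h)\zeta\|$ and $\|(1-h^\ast)\zeta\|$ are then at most $3\delta$, so that $[1-g_k'g_k'']_l\le12\delta$. One $k$ serves infinitely many $l$, which proves the claim.

By induction, there are thus $k_1<k_2<\cdots$ and contractions $g_i\in\T$ such that $[g_i]_{k_i}$ and, for $j>i$, $[1-g_i]_{k_j}$ are at most $2^{-i}\theta/8$. Put $p_i:=\frac12(1+g_i)$, $q_i:=\frac12(1-g_i)$, and
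\[
 x_j:=p_1\cdots p_{j-1}\,q_j\,y_{k_j}\,q_j\,p_{j-1}\cdots p_1\in\T.
\]
As $p_i^\ast p_i+q_i^\ast q_i\le1$ and $p_ip_i^\ast+q_iq_i^\ast\le1$, the column $(q_jp_{j-1}\cdots p_1)_j$ and the row $(p_1\cdots p_{j-1}q_j)_j$ are contractions. Hence $\sum_jx_j$ is weakly unconditionally Cauchy.

Use (\ref{cs}) to replace the $p_i$ by $1$, from the outside inwards, and then $q_j$ by $\frac12$. This gives $|\beta_{k_j}(x_j-\frac14y_{k_j})|\le\theta/8$. Finally, $\alpha_{k_j}(x_j)\to0$ because $\alpha\mapsto(\alpha(x_j))_j$ maps weakly compact sets to norm compact subsets of $\ell^1$. Therefore $\liminf_j|\phi_{k_j}(x_j)|\ge\theta/8$.
\end{proof}

For an operator $u$, let $\tau(u)$ be the infimum of $\|\alpha\|\|\beta\|$ over all factorizations $u=\beta\alpha$ through $\T$. For a Banach space $Z$, put
\[
 \tau_m(Z):=\sup\{\tau(u):u\colon F\to Z,\ \dim F\le m,\ \|u\|\le1\}.
\]
Since $\ell^\infty(\T)$ is isometric to a $1$-complemented subspace of $\T$, the quantity $\tau$ is an ideal norm. For the same reason, $\tau_m$ of a countable $\ell^\infty$-sum is the supremum of its values on the summands.

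A space of block triangular matrices arises from some $\T_d$ by selecting rows and columns, so its identity has $\tau$-norm one. The same is then true of $\M$ and of $\B(\ell^2)$, which is $1$-complemented in $\M$.

\begin{corollary}\label{cotype}
There are $c,\sigma>0$ such that $\tau(\id_{\ell^1_m})\ge cm^\sigma$ for all $m$.
\end{corollary}

\begin{proof}
It suffices to show that $\T^\ast$ has finite cotype. Otherwise it contains the spaces $\ell^\infty_m$ uniformly, by the Maurey--Pisier theorem (see \cite{DJT}), and so $\T$ contains the spaces $\ell^1_m$ uniformly complemented. Then $\lsum{\infty}_m\ell^1_m$ is complemented in $\T$. This sum has a complemented copy of $\ell^1$ (\cite{Joh}), contrary to Theorem \ref{TV}.
\end{proof}

We end this section with two standard facts on Hilbert couples (compare \cite{Ovc}). Call $\varphi\colon(0,\infty)\to[0,\infty)$ \emph{quasi-concave} if $\varphi(t)$ is non-decreasing and $\varphi(t)/t$ is non-increasing.

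\begin{lemma}\label{couple}
Let $H$ be a finite-dimensional Hilbert space, and let $D$ be a positive operator on $H$ whose eigenvalues are integer powers of $2$. Put $\|S\|_D:=\max\{\|S\|,\|D^{1/2}SD^{-1/2}\|\}$. Then:
\begin{items}
\item the identity of $(\B(H),\|\cdot\|_D)$ has $\tau$-norm at most $C$;
\item $\|\varphi(D)^{1/2}Sy\|\le2\|S\|_D\|\varphi(D)^{1/2}y\|$ for $y\in H$ and quasi-concave $\varphi$.
\end{items}
\end{lemma}

\begin{proof}
Write $D=\sum_l2^{-l}Q_l$ with spectral projections $Q_l$, and let $S_r:=\sum_lQ_lSQ_{l+r}$. Then $\|S_r\|\le\|S\|$ and $D^{1/2}S_rD^{-1/2}=2^{r/2}S_r$. Summing geometric series shows that $\|S\|_D$ is equivalent, with absolute constants, to
\[
 \max\Big\{\Big\|\sum_{r\le0}S_r\Big\|,\ \Big\|\sum_{r>0}2^{r/2}S_r\Big\|\Big\}.
\]
This is the norm of a direct sum of two spaces of block triangular matrices, whence (i).

For $\lambda>0$, we have
\[
 \langle\lambda D(1+\lambda D)^{-1}y,y\rangle
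 =\min_{y=y_0+y_1}\big(\|y_0\|^2+\lambda\|D^{1/2}y_1\|^2\big),
\]
and $S$ increases the right hand side by a factor of at most $\|S\|_D^2$. A quasi-concave function is within a factor $2$ of its least concave majorant. On the spectrum of $D$, that majorant is a positive combination of functions $\min\{1,\lambda t\}$, each of which is within a factor $2$ of $\lambda t/(1+\lambda t)$. This gives (ii).
\end{proof}

\section{The spaces $X(\Omega)$}

All sets of integers in this section are finite subsets of $[3,\infty)$. The \emph{Schreier family} $\Sch_0$ consists of the sets with at most one element. The family $\Sch_{k+1}$ consists of the unions $A_1\cup\cdots\cup A_r$ with $A_i\in\Sch_k$ and $r\le A_1<\cdots<A_r$ (\cite{AA}). We write $\rk A$ for the least $k$ with $A\in\Sch_k$.

We use the following standard properties (see \cite{OTW}). The families increase with $k$, and they are stable under taking subsets and under moving elements to the right. Moreover, $A\in\Sch_{k+l}$ if and only if $A$ is a union of successive members of $\Sch_l$ whose minima form a member of $\Sch_k$.

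If $\Part$ is a partition of an interval into intervals and $B$ is a subset of that interval, let
\[
 \rk_\Part B:=\rk\{\min I:I\in\Part,\ I\cap B\ne\emptyset\}.
\]

\begin{lemma}\label{rank}
\begin{items}
\item A union of at most $2^{2^n}$ subsets of $[n,\infty)$, each of rank at most $k$, has rank at most $k+3$.
\item $\rk B\le\rk_\Part B+\max_{I\in\Part}\rk(B\cap I)$.
\item Let $B'$ be the union of those $I\in\Part$ that meet $B$ and satisfy $\rk(B\cap I)\ge t$. If $B'\neq\emptyset$, then $t\le\rk B$ and $\rk_\Part B'\le\rk B-t+2$.
\end{items}
\end{lemma}

\begin{proof}
(i) As in \cite{ADKM}, a union of $r$ members of $\Sch_k$ is a union of at most $r$ successive ones. Indeed, suppose this holds for $k$, and let $A$ be a union of $r$ members of $\Sch_{k+1}$ with minima $m_1\le\cdots\le m_r$. Split $A$ greedily into successive members of $\Sch_k$. By the induction hypothesis, the first $m_1+\cdots+m_i$ pieces cover $A\cap[3,m_{i+1})$, and there are at most $m_1+\cdots+m_r$ pieces in all. Group them into batches of $m_1,m_2,\ldots$ pieces; each batch belongs to $\Sch_{k+1}$.

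It remains to note that $[n,n2^n)\in\Sch_2$, so that $[n,n+2^{2^n})\in\Sch_3$.

(ii) is immediate from the properties listed above.

(iii) Clearly, $t\le\rk B$. If $t\ge1$, split $B$ into successive members of $\Sch_{t-1}$ whose set $M$ of minima has rank at most $\rk B-t+1$. If $t=0$, let $M:=B$. Each interval that makes up $B'$ meets $M$. The minima of these intervals, except for the first, are therefore obtained by moving elements of $M$ to the right. Adding the first one raises the rank by at most one.
\end{proof}

\begin{lemma}\label{level}
Let $n>L$, let $M\in\Sch_L$ be contained in $[n,\infty)$, and let $\mu$ be a finite measure on $M$. Then there is $l\colon M\to\{0,\ldots,L\}$ such that
\[
 \rk\{l\le s\}\le s+3\qquad\text{and}\qquad
 \mu\{p\in A:l(p)>\rk A\}\le2^{-n}\mu(M)
\]
for all $s\ge0$ and all $A\subset M$.
\end{lemma}

\begin{proof}
For $s<L$, let $B_s$ be the union of a maximal disjoint family of sets of rank at most $s$ and of measure greater than $2^{-n}\mu(M)$. Such a family has at most $2^n$ members. Put $B_L:=M$ and $l(p):=\min\{s:p\in B_s\}$. Lemma \ref{rank}(i) gives the first assertion, and maximality gives the second.
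\end{proof}

For an interval $\Omega$, let $X(\Omega)$ be $\mathbb C^\Omega$ with the norm given by
\[
 \|x\|^2:=\sum_{k=0}^\infty2^{-k}\max_{A\in\Sch_k}\|1_Ax\|_2^2.
\]
Norms of this kind are familiar from the construction of weak Hilbert spaces (\cite{Edg}, \cite{ACK}). The unit vectors form a $1$-unconditional basis and have norm $\sqrt2$. If $\Omega\in\Sch_L$, then
\begin{equation}\label{dist}
 2^{-L}\|x\|_2^2\le\|x\|^2\le2\|x\|_2^2.
\end{equation}
As usual, $\gamma_2$ denotes the norm of factorization through Hilbert space.

\begin{lemma}\label{hilb}
\begin{items}
\item A subspace of $X(\Omega)$ that is supported in $[n,\infty)$ and has dimension at most $2^{n-4}$ is $8$-Hilbertian and $8$-complemented.
\item Suppose that $25^d\le2^{\min\Omega-4}$. Then each subspace of $X(\Omega)$ of dimension at most $d$ is the range, and each subspace of codimension at most $d$ is the kernel, of a projection $Q$ with $\gamma_2(Q)\le C$.
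\end{items}
\end{lemma}

\begin{proof}
(i) The unit sphere of the subspace $F$ has a $\frac18$-net with at most $17^{2\dim F}\le2^{2^n}$ elements. For each $k$, let $U_k\subset[n,\infty)$ be the union of sets at which the $k$-th maximum is attained, one for each element of the net. Then $\rk U_k\le k+3$. The Hilbertian seminorm $h(x):=(\sum_k2^{-k}\|1_{U_k}x\|_2^2)^{1/2}$ thus satisfies $h\le4\|\cdot\|$. It is at least $1$ on the net, and so $h\ge\frac12\|\cdot\|$ on $F$. Now take the $h$-orthogonal projection onto $F$.

(ii) The assertion on ranges follows from (i). Let $\pi$ be a quotient map onto a space $G$ of dimension at most $d$. A $\frac12$-net in the sphere of $G^\ast$ yields a subspace $F$ with $\dim F\le25^d$ whose unit ball is mapped onto a set containing half the unit ball of $G$. Since $F$ is $8$-Hilbertian, $\pi$ has a right inverse $s\colon G\to F$ with $\|s\|\le16$. Put $Q:=s\pi$.
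\end{proof}

To see that (\ref{dist}) is sharp in order of magnitude, we use the usual repeated averages. Let $\Omega(0,n):=\{n\}$, and let $\nu_{0,n}$ be the point mass at $n$. Let $\Omega(k+1,n)$ be the union of $n$ adjacent intervals $\Omega(k,n_1)<\cdots<\Omega(k,n_n)$ with $n_1=n$, and put $\nu_{k+1,n}:=\frac1n\sum_i\nu_{k,n_i}$. Then $\Omega(k,n)\in\Sch_k$.

We have $\nu_{k,n}(A)\le6/n$ whenever $\rk A<k$. This is clear for $k=1$. For the induction step, let $A\subset\Omega(k+1,n)$ have rank at most $k$ and begin in $\Omega(k,n_i)$. It is then a union of fewer than $n_{i+1}$ sets of rank less than $k$. Since the $n_i$ at least double at each step, we get
\[
 n\,\nu_{k+1,n}(A)\le1+\sum_{r\ge0}\min\{1,6\cdot2^{-r}\}\le6.
\]
In particular,
\begin{equation}\label{flat}
 \|\sqrt{\nu_{k,n}}\|_2=1\qquad\text{and}\qquad
 \|\sqrt{\nu_{k,n}}\|^2\le14\cdot2^{-k}\qquad(n\ge2^k).
\end{equation}

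\section{Subspaces of $\B(X(\Omega))$ of small dimension}

This section is devoted to the proof of the following theorem. Its point is that $C$ does not depend on $L$.

\begin{theorem}\label{local}
For all $L,m\in\mathbb N$, there is $n_0$ such that $\tau_m(\B(X(\Omega)))\le C$ for every interval $\Omega\in\Sch_L$ with $\min\Omega\ge n_0$.
\end{theorem}

Fix $L$ and $m$, and let $n:=\min\Omega$ be large. The symbols $O(\cdot)$ and $o(1)$ refer to $n\to\infty$. They may depend on $L$ and $m$, but on nothing else.

Choose partitions $\Part_0,\ldots,\Part_L$ of $\Omega$ into intervals as follows: $\Part_0$ consists of the singletons, $\Part_L=\{\Omega\}$, and each $I\in\Part_a$ with $a\ge1$ is a union of at most $\min I$ members of $\Part_{a-1}$. Let $I_a(j)$ be the member of $\Part_a$ containing $j$, and put $\rk_a:=\rk_{\Part_a}$. Note that $\rk_a\le L$. Applying Lemma \ref{rank} to sets of minima of members of $\Part_a$, we see that it remains valid with $\rk_a$ in place of $\rk$ and with $\Part=\Part_b$ for $b\ge a$.

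We first treat block diagonal operators on a model space. Let $J\subset\Omega$, and let $H_{j,a}$, for $j\in J$ and $0\le a\le L$, be finite-dimensional Hilbert spaces. Let $Y$ be their direct sum with the norm given by
\begin{equation}\label{Y}
 \|y\|_Y^2:=\sum_{a=0}^L\sum_{s=0}^\infty2^{-s}
 \max_{B\subset J,\ \rk_aB\le s}\ \sum_{j\in B}\|y_{j,a}\|^2.
\end{equation}
Let $P_j$ be the coordinate projection onto $H_j:=\bigoplus_aH_{j,a}$.

\begin{proposition}\label{diag}
Let $u\colon F\to\B(Y)$ be a contraction with $\dim F\le m$, and let $\nu$ be a probability measure on $J$. Then there is $J'\subset J$ with $\nu(J')\ge1-o(1)$ such that, for all unimodular scalars $\theta_j$, the map
\[
 F\to\B(Y),\qquad f\mapsto\sum_{j\in J'}\theta_jP_ju(f)P_j
\]
has $\tau$-norm at most $C$.
\end{proposition}

\begin{proof}
We define a Hilbert couple on each $H_j$ and factor the map through the operators on these couples.

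For $a\le b$ and $I\in\Part_b$, apply Lemma \ref{level} to the image of $\nu|_I$ under $j\mapsto\min I_a(j)$. This produces functions $l_{a,b}\colon J\to\{0,\ldots,L\}$ such that
\begin{align}
 \rk_a\{j\in J\cap I:l_{a,b}(j)\le s\}&\le s+3&&(I\in\Part_b,\ s\ge0),\label{la}\\
 \nu\{j\in B:l_{a,b}(j)>\rk_a(B\cap I_b(j))\}&\le2^{-n}&&(B\subset J).\label{lb}
\end{align}
Put $l_a:=l_{a,L}$. Outside a set of measure $o(1)$, we have
\begin{equation}\label{add}
 l_{a,b}(j)+l_b(j)\le l_a(j)+5\qquad(a\le b).
\end{equation}
Indeed, fix $a\le b$ and $s,t\le L$, and let $B:=\{l_a\le s\}$. Let $B'$ be the union of the $I\in\Part_b$ that meet $B$ and satisfy $\rk_a(B\cap I)\ge t$. By (\ref{lb}), the points $j\in B$ with $l_{a,b}(j)=t$ lie in $B'$, apart from a set of measure at most $2^{-n}$. If $B'\ne\emptyset$, then $\rk_bB'\le s-t+5$ by (\ref{la}) and Lemma \ref{rank}(iii). By (\ref{lb}) again, $l_b\le s-t+5$ on $J\cap B'$, apart from a set of measure at most $2^{-n}$. There are only $O(1)$ choices of $a,b,s,t$, so (\ref{add}) follows.

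Let $D_j$ be the operator on $H_j$ that multiplies $H_{j,a}$ by $2^{-l_a(j)}$. By (\ref{la}),
\begin{equation}\label{lower}
 \sum_j\|D_j^{1/2}P_jy\|^2\le8\|y\|_Y^2\qquad(y\in Y).
\end{equation}
Call a function $w$ \emph{admissible} if $w(j,a)=\sum_s2^{-s}1_{B_{a,s}}(j)$ for sets $B_{a,s}\subset J$ with $\rk_aB_{a,s}\le s$. Then $\|y\|_Y^2$ is the maximum of $\sum_{j,a}w(j,a)\|y_{j,a}\|^2$ over the admissible $w$.

Let $T\in\B(Y)$ be a contraction. With orthonormal bases in the spaces $H_{j,a}$, the space $Y$ is a $2$-convex lattice. By the little Grothendieck theorem (see \cite{DJT}), an operator $R$ from $Y$ into a Hilbert space satisfies
\[
 \sum_i\|Ry_i\|^2\le2\|R\|^2\Big\|\Big(\sum_i|y_i|^2\Big)^{1/2}\Big\|_Y^2.
\]
Together with (\ref{lower}), Maurey's separation argument therefore gives $\bar w$ in the convex hull of the admissible functions such that
\begin{equation}\label{maurey}
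 \sum_j\|D_j^{1/2}P_jTy\|^2\le16\sum_{j,a}\bar w(j,a)\|y_{j,a}\|^2\qquad(y\in Y).
\end{equation}
For admissible $w$, we infer from (\ref{lb}) that
\[
 \int\big(w(j,a)-2^{1-l_a(j)}\big)_+\,d\nu(j)
 \le\sum_s2^{-s}\nu\{j\in B_{a,s}:l_a(j)>s\}\le2^{1-n}.
\]
By convexity, the same bound holds for $\bar w$. Hence, outside a set of measure $o(1)$, we have $\bar w(j,a)\le3\cdot2^{-l_a(j)}$ for all $a$.

For such $j$, apply (\ref{maurey}) to $y\in H_j$. Since $P_j$ is contractive and $\|\cdot\|_Y$ is a multiple of the Hilbert norm on $H_j$, we get $\|P_jTP_j\|_{D_j}\le C$. Let $T$ run through the image under $u$ of a $\frac12$-net in the sphere of $F$ with at most $25^m$ elements. We obtain $J'\subset J$ of measure $1-o(1)$ on which (\ref{add}) holds and
\begin{equation}\label{into}
 \|P_ju(f)P_j\|_{D_j}\le C\|f\|\qquad(f\in F,\ j\in J').
\end{equation}

In view of (\ref{into}) and Lemma \ref{couple}(i), it remains to show that $S:=\sum_{j\in J'}S_jP_j$ has norm at most $C$ on $Y$ whenever $\|S_j\|_{D_j}\le1$ for all $j\in J'$. Let $w$ be admissible, with sets $B_{a,s}$, and put
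\[
 \varphi_j(\lambda):=\max_bw(j,b)\min\{1,2^{l_b(j)}\lambda\},
 \qquad\tilde w(j,a):=\varphi_j(2^{-l_a(j)}).
\]
Then $\varphi_j$ is quasi-concave and $w\le\tilde w\le2$. By Lemma \ref{couple}(ii),
\begin{equation}\label{env}
 \sum_{j,a}w(j,a)\|(Sy)_{j,a}\|^2\le4\sum_{j\in J'}\sum_a\tilde w(j,a)\|y_{j,a}\|^2.
\end{equation}

We claim that $\tilde B_{a,s}:=\{j\in J':\tilde w(j,a)>2^{-s}\}$ satisfies $\rk_a\tilde B_{a,s}\le s+11$. We may suppose that $s<L$. The set $\tilde B_{a,s}$ is covered by the $O(1)$ sets
\[
 \{j\in J'\cap B_{b,r}:l_a(j)-l_b(j)\le s-r\}\qquad(0\le b\le L,\ 0\le r\le s).
\]
If $b\le a$, such a set has $\rk_a$ at most $r+2$, by Lemma \ref{rank}(iii) with $t=0$. If $b>a$, then $l_{a,b}\le s-r+5$ on it by (\ref{add}). By (\ref{la}) and Lemma \ref{rank}(ii), its $\rk_a$ is then at most $r+(s-r+8)=s+8$. Lemma \ref{rank}(i) now yields the claim.

Since $\tilde w(j,a)\le\sum_s2^{1-s}1_{\tilde B_{a,s}}(j)$ for $j\in J'$, the right hand side of (\ref{env}) is at most $C\|y\|_Y^2$, as required.
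\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{local}}]
Write $X:=X(\Omega)$, and let $u\colon F\to\B(X)$ be a contraction with $\dim F\le m$. Choose a functional $\Phi$ on $\B(F,\B(X))$ with $\Phi(u)=\tau(u)$ and $|\Phi(v)|\le\tau(v)$ for all $v$. With an Auerbach basis $(f_i)$ of $F$, write
\[
 \Phi(v)=\sum_i\tr(\phi_iv(f_i)).
\]
By (\ref{dist}), the operator norms on $X$ and on $\ell^2(\Omega)$ differ by a factor of at most $R:=2^{(L+1)/2}$. Testing $\Phi$ on maps of rank one shows that $\|\phi_i\|_1\le R$, where Schatten norms refer to $\ell^2(\Omega)$.

\emph{Separating the singular values.} Number the terms in the singular value decomposition of each $\phi_i$ in decreasing order. Let $q:=mR^2$. For some $r_0\in\{1,\ldots,q\}$, the terms whose numbers lie in
\[
 \bigcup_{j\in J_0}(j,j^2],\qquad J_0:=\{n^{2^r}:r=r_0,\,r_0+q,\,r_0+2q,\ldots\},
\]
have total trace norm, summed over $i$, at most $mR/q=1/R$. We discard these terms.

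For $j\in\{n\}\cup J_0$, let $j^+$ be the next element of $J_0$, so that $j^+\le j^{2^q}$. Let $\phi_{i,n}$ be the sum of the terms of $\phi_i$ numbered up to $n^+$. For $j\in J_0$, let $\phi_{i,j}$ be the sum of those numbered in $(j^2,j^+]$. These operators vanish unless $j$ lies in $J:=(\{n\}\cup J_0)\cap\Omega$, and
\begin{equation}\label{small}
 \|\phi_{i,j}\|_\infty\le R/j^2\qquad(j\in J,\ j\ne n).
\end{equation}
Let $G_j$ be the span of the ranges of all $\phi_{i,j}$ and $\phi_{i,j}^\ast$, and let $\Pi_j$ be the orthogonal projection onto it. We have $\dim G_j\le2mj^+$.

\emph{Constructing the blocks.} Apply Lemma \ref{level}, with $j$ in place of $n$, to the measure $\mu_j(A):=\tr(1_A\Pi_j)$ on $\Omega\cap[j,\infty)$, and call the resulting function $t_j$. For $0\le a,t\le L$, let
\[
 A_{j,a,t}:=\{p\ge j:p\in I_a(j)\setminus I_{a-1}(j),\ t_j(p)=t\},
\]
where $I_{-1}(j):=\emptyset$. For fixed $j$, these sets partition $\Omega\cap[j,\infty)$, and $\rk A_{j,a,t}\le t+3$.

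Let $H^0_{j,a,t}\subset\ell^2(A_{j,a,t})$ be spanned by the left singular vectors of $1_{A_{j,a,t}}\Pi_j$ with singular value at least $1/j$. Inductively, let $H_{j,a,t}$ consist of the vectors of $H^0_{j,a,t}$ that are orthogonal to all $H_{j',a',t'}$ with $j'<j$. The spaces $H_{j,a,t}$ are then mutually orthogonal. Let $P_{j,a,t}$ be the orthogonal projections onto them, and let $P_j:=\sum_{a,t}P_{j,a,t}$.

The spaces with $j'<j$ have total dimension $O(j)$. Hence $1-P_j$ is the sum of a projection whose restriction to $G_j$ has norm at most $(L+1)/j$ and a projection of rank $O(j)$. The latter vanishes for $j=n$. With (\ref{small}), this yields
\[
 \|\phi_{i,j}-P_j\phi_{i,j}P_j\|_1=O(1/j).
\]
Put $\Phi_j(v):=\sum_i\tr(\phi_{i,j}P_jv(f_i)P_j)$. As $\sum_{j\in J}1/j=o(1)$, we have, for large $n$,
\begin{equation}\label{approx}
 \Big|\Phi(v)-\sum_{j\in J}\Phi_j(v)\Big|\le2\|v\|\qquad(v\in\B(F,\B(X))).
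\end{equation}

\emph{Comparing with the model.} Let $Y$ be the space (\ref{Y}) formed from $H_{j,a}:=\bigoplus_tH_{j,a,t}$. Define $\Gamma\colon Y\to X$ and $\Lambda\colon X\to Y$ by
\[
 \Gamma y:=\sum_{j,a,t}2^{t/2}y_{j,a,t},\qquad
 (\Lambda x)_{j,a,t}:=2^{-t/2}P_{j,a,t}x.
\]
We show that both have norm at most $C$.

Each $z\in H_{j,a,t}$ equals $1_{A_{j,a,t}}x$ for some $x\in G_j$ with $\|x\|_2\le j\|z\|_2$. If $U\cap I_a(j)$ is empty or has rank less than $t$, the choice of $t_j$ therefore gives
\[
 \|1_Uz\|_2^2\le\mu_j(U\cap A_{j,a,t})\|x\|_2^2\le\delta_j\|z\|_2^2,
 \qquad\delta_j:=2m\,j^{2+2^q}2^{-j}.
\]
Note that $\sum_{j\ge n}\delta_j=o(1)$.

Given $y\in Y$, let $U_k\in\Sch_k$ attain the $k$-th maximum in $\|\Gamma y\|^2$. Let $B^k_{a,t}$ be the set of $j\in J$ for which $U_k\cap I_a(j)$ is non-empty and of rank at least $t$. By Lemma \ref{rank}(iii), it is empty for $t>k$, and otherwise $\rk_aB^k_{a,t}\le k-t+2$. Use orthogonality for the terms with $j\in B^k_{a,t}$ and the Cauchy--Schwarz inequality for the others. As $\|y\|_2^2\le2^L\|y\|_Y^2$, we obtain
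\[
 \|1_{U_k}\Gamma y\|_2^2\le2\sum_{a,t}2^t\sum_{j\in B^k_{a,t}}\|y_{j,a,t}\|^2+o(1)\|y\|_Y^2.
\]
Multiply by $2^{-k}$, sum over $k$, and substitute $s=k-t$. Since $\rk_a\bigcup_tB^{s+t}_{a,t}\le s+5$, it follows that $\|\Gamma y\|^2\le(2^6+o(1))\|y\|_Y^2$.

Given $x\in X$, let $B_{a,s}$ attain the maxima in $\|\Lambda x\|_Y^2$. Bessel's inequality gives
\[
 \|\Lambda x\|_Y^2\le\sum_k2^{-k}\|1_{W_k}x\|_2^2,\qquad
 W_k:=\bigcup_a\ \bigcup_{s+t=k}\ \bigcup_{j\in B_{a,s}}A_{j,a,t}.
\]
Let $a\ge1$ and $I'\in\Part_{a-1}$. The sets $A_{j,a,t}$ with $j\in J\cap I'$ lie beyond $\max I'$, and there are at most $\max I'$ of them. Their union thus has rank at most $t+6$. As $I\in\Part_a$ contains at most $\min I$ such intervals $I'$, the union over $j\in J\cap I$ has rank at most $t+9$. This bound is trivial for $a=0$. Parts (ii) and (i) of Lemma \ref{rank} now show that $\rk W_k\le k+12$. Hence $\|\Lambda\|\le2^6$.

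\emph{Conclusion.} Let $\nu(j):=|\Phi_j(u)|=\theta_j\Phi_j(u)$ with $|\theta_j|=1$. By (\ref{approx}), we have $\tau(u)\le\nu(J)+2$, and we may suppose that $\nu\ne0$. Apply Proposition \ref{diag} to the normalizations of $\nu$ and of $f\mapsto\Lambda u(f)\Gamma$. We get $J'$ with $\nu(J')\ge\frac12\nu(J)$ such that
\[
 v(f):=\Gamma\Big(\sum_{j\in J'}\theta_jP_j\Lambda u(f)\Gamma P_j\Big)\Lambda
 =\sum_{j\in J'}\theta_jP_ju(f)P_j
\]
satisfies $\tau(v)\le C$. By (\ref{approx}) once more,
\[
 \nu(J')=\sum_{j\in J}\Phi_j(v)\le|\Phi(v)|+2\|v\|\le3\tau(v).
\]
Thus $\tau(u)\le6\tau(v)+2\le C$.
\end{proof}

\section{A non-Hilbertian space $E$ for which $\B(E)$ is a Grothendieck space}

Let $m_i:=2^{i^2}$. Choose integers $n_i\ge m_i$ inductively, and put $\Omega_i:=\Omega(i,n_i)$ and $X_i:=X(\Omega_i)$. We take $n_i$ beyond $\Omega_{i-1}$ and so large that
\begin{itemize}
\item Theorem \ref{local}, with $L=i+4$ and $m=m_i$, applies to intervals beginning at $n_i$, and
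\item Lemma \ref{hilb}(ii) applies to $X_i$ with $d=m_i^2\sum_{k<i}\dim X_k$.
\end{itemize}
Our space is
\[
 E:=\lsum{2}_{i=1}^\infty X_i.
\]

\begin{lemma}\label{tail}
Let $Z:=\ell^2\oplus_2\lsum{2}_{i\ge i_0}X_i$ and $m:=m_{i_0}$. Then $\tau_m(\B(Z))\le C$.
\end{lemma}

\begin{proof}
Append to $\Omega_i$ an interval of length $m_i\dim X_i$. It has rank at most $3$, so the corresponding summand is $4$-Hilbertian by (\ref{dist}), and the enlarged interval belongs to $\Sch_{i+4}$. Passing to corners in Theorem \ref{local}, we find that
\begin{equation}\label{corners}
 \tau_m(\B(X_i)),\quad\tau_m(\B(K,X_i)),\quad\tau_m(\B(X_i,K))\ \le\ C
\end{equation}
for $i\ge i_0$ and every Hilbert space $K$ with $\dim K\le m\dim X_i$.

Let $F\subset\B(\ell^2,Z)$ have dimension at most $m$, and write $T_i\colon\ell^2\to X_i$ for the components of $T\in F$. Let $N_i$ be the span of the spaces $(\ker T_k)^\perp$ with $T\in F$ and $i_0\le k\le i$, and put $K_i:=N_i\ominus N_{i-1}$. Then $\dim K_i\le m\dim X_i$. Lemma \ref{hilb}(ii) provides projections $Q_i$ on $X_i$, with $\gamma_2(Q_i)\le C$, that fix $T_iN_{i-1}$ for all $T\in F$. Put $Q:=\id_{\ell^2}\oplus\bigoplus_iQ_i$.

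The map $T\mapsto QT$ factors through $\B(\ell^2)$ with constant $C$. For $T\in F$, the operator $(1-Q)T$ is a direct sum of operators $K_i\to X_i$. By (\ref{corners}), it follows that $\tau_m(\B(\ell^2,Z))\le C$. The transposed argument, with the assertion on kernels in Lemma \ref{hilb}(ii), gives $\tau_m(\B(Z,\ell^2))\le C$.

Now let $F\subset\B(Z)$ have dimension at most $m$, and write $T_{ik}\colon X_k\to X_i$ for the matrix entries of $T$. Choose projections $Q_i,Q_i'$ on $X_i$, of $\gamma_2$-norm at most $C$, such that $Q_iT_{ik}=T_{ik}$ and $T_{ki}Q_i'=T_{ki}$ for $T\in F$ and $k<i$. Form $Q$ and $Q'$ as before, and write
\[
 T=QT+(1-Q)TQ'+(1-Q)T(1-Q')\qquad(T\in F).
\]
As functions of $T$, the first two terms factor with constant $C$ through $\B(Z,\ell^2)$ and $\B(\ell^2,Z)$, respectively. The third is block diagonal, so (\ref{corners}) applies to it.
\end{proof}

Recall that a Banach space is a \emph{weak Hilbert space} if there is $\lambda$ such that each finite-dimensional subspace $F$ contains a $\lambda$-Hilbertian subspace of dimension at least $\frac12\dim F$ that is $\lambda$-complemented in the whole space (\cite{Pis1}).

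\begin{theorem}\label{main}
The space $E$ is a weak Hilbert space with a $1$-unconditional basis, and it is not isomorphic to a Hilbert space. Moreover:
\begin{items}
\item $\B(E)$ has property {\rm(V)} and is a Grothendieck space;
\item $E\hat\otimes E^\ast$ has finite cotype.
\end{items}
\end{theorem}

\begin{proof}
The unit vectors form a $1$-unconditional basis of constant norm. By (\ref{flat}), it is not equivalent to the unit vector basis of $\ell^2$, so $E$ is not Hilbertian.

Let $F\subset E$ have large finite dimension $d$, and let $F_0$ consist of its elements supported in $[\lceil d/2\rceil,\infty)$. Then $\dim F_0\ge d/2$. Lemma \ref{hilb}(i) applies to the projection of $F_0$ into each $X_i$. Hence $F_0$ lies in an $8$-Hilbertian, $8$-complemented subspace of $E$, and $E$ is a weak Hilbert space.

(i) Let $(T_k)$ be a bounded sequence in $\B(E)$. As $E$ is an $\ell^2$-sum of finite-dimensional spaces, a gliding hump argument groups the summands into successive finite blocks, with projections $R_1,R_2,\ldots$, such that
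\[
 T_k-\sum_{e=-1}^1\ \sum_{r\ge2}R_rT_kR_{r+e}
\]
is compact for every $k$.

Fix $e\in\{-1,0,1\}$ and $r\ge2$. Since $m_{r-1}\ge r$, Lemma \ref{tail} shows that the map $T\mapsto R_rTR_{r+e}$ on the span of $T_1,\ldots,T_r$ factors through $\T$ as $\beta_{r,e}\alpha_{r,e}$, with $\|\alpha_{r,e}\|\le1$ and $\|\beta_{r,e}\|\le C$. The formula
\[
 \Psi((z_{r,e})):=\sum_{r,e}R_r\beta_{r,e}(z_{r,e})R_{r+e}
\]
defines a bounded operator $\Psi\colon\ell^\infty(\T)\to\B(E)$. Let $z_k\in\ell^\infty(\T)$ have the entries $\alpha_{r,e}(T_k)$ for $r\ge k$ and $0$ otherwise. Then $(z_k)$ is bounded, and $(T_k-\Psi z_k)$ is a bounded sequence in the space $\K(E)$ of compact operators.

The space $\K(E)$ is an $M$-ideal in its bidual $\B(E)$ and consequently has property (V) (\cite[Chapters III and VI]{HWW}). So does $\ell^\infty(\T)$, by Theorem \ref{TV}. If $U$ is an unconditionally converging operator on $\B(E)$, then $U|_{\K(E)}$ and $U\Psi$ are thus weakly compact, and $(UT_k)$ has a weakly convergent subsequence. Hence $\B(E)$ has property (V). Being the dual of $E\hat\otimes E^\ast$, it is a Grothendieck space.

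(ii) By (\ref{dist}), the first $i-1$ summands of $E$ span a $2^{i/2}$-Hilbertian space. Lemma \ref{tail} therefore gives $\tau_{m_i}(\B(E))\le C2^i$. If $E\hat\otimes E^\ast$ had no finite cotype, its dual would contain the spaces $\ell^1_m$ uniformly complemented. Then $2^{-i}\tau(\id_{\ell^1_{m_i}})$ would be bounded, which contradicts Corollary \ref{cotype} because $m_i=2^{i^2}$.
\end{proof}

\section{A weak Hilbert space $E'$ for which $\B(E')$ is not a Grothendieck space}

The weak Hilbert property alone does not account for Theorem \ref{main}. To see this, we let the coordinates be vectors, measured in a Hilbert norm that changes slowly with the rank.

Fix $d\in\mathbb N$. There are $L$ and Hilbert norms $\rho_0,\rho_1,\ldots$ on $\mathbb C^d$, with $\rho_k=\rho_L$ for $k\ge L$, such that
\begin{equation}\label{rho}
 \rho_k^2\le\tfrac54\rho_{k+1}^2\qquad\text{and}\qquad
 \tfrac12\|v\|_1\le\max_k\rho_k(v)\le\|v\|_1\qquad(v\in\mathbb C^d).
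\end{equation}
Indeed, list the positive definite forms $\frac12|\langle v,z\rangle|^2+\frac12\|v\|_2^2$ for $z\in\{\pm1,\pm i\}^d$, and pass from each to the next by convex combinations in small steps.

Let $\Omega:=\Omega(L,n)$ with $n\ge2^L$, and let $X^\rho(\Omega)$ be $(\mathbb C^d)^\Omega$ with
\[
 \|x\|^2:=\sum_{k=0}^\infty2^{-k}\max_{A\in\Sch_k}\sum_{p\in A\cap\Omega}\rho_k(x_p)^2.
\]

\begin{lemma}\label{ell1}
The identity of $\ell^1_d$ factors through $\B(X(\Omega),X^\rho(\Omega))$ with constant at most $8$.
\end{lemma}

\begin{proof}
To $v\in\ell^1_d$ assign the operator $x\mapsto(x_pv)_p$, whose norm is at most $\|v\|_1$. To an operator $T$ with diagonal entries $v_p\in\mathbb C^d$ assign $\sum_p\nu_{L,n}(p)v_p$. The composition of these maps is the identity of $\ell^1_d$.

Let $\|T\|\le1$. By unconditionality, $x\mapsto(x_pv_p)_p$ is a contraction. Let $k\le L$, and apply this contraction to $\sqrt{\nu_{k,n'}}$, where $\Omega(k,n')\subset\Omega$. As $\Omega(k,n')\in\Sch_k$, we infer from (\ref{flat}) that
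\[
 \sum_p\nu_{k,n'}(p)\rho_k(v_p)^2\le14.
\]
Since $\nu_{L,n}$ is a convex combination of such measures $\nu_{k,n'}$, it follows that $\rho_k(\sum_p\nu_{L,n}(p)v_p)\le4$ for every $k\le L$. Now use (\ref{rho}).
\end{proof}

\begin{theorem}\label{negative}
There is a weak Hilbert space $E'$, which is an $\ell^2$-sum of finite-dimensional spaces, such that $\B(E')$ contains a complemented copy of $\ell^1$. In particular, $\B(E')$ is not a Grothendieck space.
\end{theorem}

\begin{proof}
Carry out the construction above for each $d$, on successive intervals $\Omega_d'$ with $\min\Omega_d'>d$, and put
\[
 E':=\lsum{2}_{d=1}^\infty\big(X(\Omega_d')\oplus_2X^\rho(\Omega_d')\big).
\]
The block diagonal operators are complemented in $\B(E')$. By Lemma \ref{ell1}, so is a copy of $\lsum{\infty}_d\ell^1_d$. As in \cite{Kan}, we conclude from \cite{Joh} that $\B(E')$ has a complemented copy of $\ell^1$.

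Lemma \ref{hilb}(i) holds for $X^\rho(\Omega)$ with the same proof. The only point to check is the estimate $h\le4\|\cdot\|$, which follows from (\ref{rho}) because $2^3(\frac54)^3<16$. The vectors of $E'$ supported in $[n,\infty)$ form a subspace of codimension at most $n^2$. If $F\subset E'$ has large finite dimension $N$, take $n:=\lfloor\sqrt{N/2}\rfloor$. Then $N\le2^{n-4}$, and the elements of $F$ supported in $[n,\infty)$ form a subspace of dimension at least $N/2$. As in the proof of Theorem \ref{main}, it follows that $E'$ is a weak Hilbert space.
\end{proof}

\begin{remark}
Theorem \ref{local} requires $\min\Omega$ to be large compared with the rank of $\Omega$. For this reason, our arguments do not decide whether $\B(T^{(2)})$ is a Grothendieck space, where $T^{(2)}$ is the $2$-convexified Tsirelson space.
\end{remark}

\end{document}
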